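\documentclass[11pt,reqno]{amsart}
\usepackage{latexsym,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[theorem]{Definition}
\newtheorem{rem}[theorem]{Remark}

\def\dd{\,\mathrm{d}}
\def\R{\mathbb R}
\def\E{\mathbb E}
\def\P{\mathbb P}
\def\F{\mathcal F}
\def\C{\mathcal C}
\def\W{\mathcal W}
\def\Sol{\mathcal S}
\def\K{\mathcal K}
\def\BB{\mathbb B}
\def\bX{\mathbf X}
\def\one{\mathbf 1}
\def\ve{\varepsilon}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\numberwithin{equation}{section}

\begin{document}

\title[H\"ormander's Condition and Ergodicity of Memory SDEs]{A H\"ormander Theorem for the Ergodicity of Functional SDEs with Bounded Memory}
\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{H\"ormander Condition, Delay Equation, Coupling, Exponential Mixing}

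\begin{abstract}
We show that a Lie bracket condition can replace ellipticity in the ergodic theory of functional stochastic differential equations with bounded memory. Both drift and diffusion may depend on the past. If the brackets of the noise fields span everywhere, there is at most one invariant measure. Given a Lyapunov function, a bracket condition along one accessible piece of trajectory implies exponential mixing of the segment process. For point delays the brackets may involve the drift, and a single Brownian motion is generically enough to generate all directions.
\end{abstract}

\maketitle

\section{Introduction and Statement of Results}

\noindent The segment process of a stochastic delay equation lives on a function space but is driven by finitely many Brownian motions, so it is not clear that it should forget its initial condition. Es-Sarhir, von Renesse and Scheutzow \cite{ERS} proved a Harnack inequality and the eventual strong Feller property for non-degenerate additive noise, and Wang and Yuan \cite{WY} allowed the noise to depend on the present state. As observed in \cite{ERS}, such properties can fail once the diffusion coefficient has memory. Hairer, Mattingly and Scheutzow \cite{HMS} showed that uniqueness of the invariant measure and, given a Lyapunov function, exponential mixing still hold if the diffusion matrix has a bounded right inverse; see \cite{BKS,KS} for refinements. These works invert the diffusion matrix to produce a drift which pulls two solutions together. Explicit drifts are also available for some degenerate systems of Hamiltonian type \cite{BWY1,BWY2}.

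Without memory, the natural hypothesis is H\"ormander's bracket condition. With memory, bracket conditions are known to give smooth densities for the finite dimensional variable $X(t)$, cf.\ \cite{CE,ORS}. This does not control the segment, and we know of no general ergodic theorem under such a condition.
\smallskip

In this note we prove one. The difficulties are that there is in general no stochastic flow \cite{Mo}, that the linearised dynamics is not invertible, and that the coefficients are not semimartingales along the solution. We use the brackets to show that shifts of the noise can imitate an instantaneous kick to the solution in any direction. Kicks during one memory length cancel, to first order, every perturbation of the initial segment.
\smallskip

Let $r>0$, let $\C=C([-r,0],\R^d)$ carry the sup-norm $\|\cdot\|$, and put $X_t(s)=X(t+s)$. We study the It\^o equation
\begin{equation}\label{sfde}
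\dd X(t)=V_0(X_t)\dd t+\sum_{i=1}^m V_i(X_t)\dd W^i(t),\qquad X_0=x\in\C .
\end{equation}
Call a map \emph{tame} if it is infinitely Fr\'echet differentiable and the map and each of its derivatives grow at most polynomially. Throughout, $V_0,\dots,V_m:\C\to\R^d$ are tame and
\begin{equation}\label{mono}
\begin{gathered}
\langle V_0(x)-V_0(y),x(0)-y(0)\rangle\le L\|x-y\|^2,\\
\sum_{i=1}^m|V_i(x)-V_i(y)|^2\le L\|x-y\|^2 .
\end{gathered}
\end{equation}
Then \eqref{sfde} has a unique global solution $X^x$, cf.\ \cite{RS}. It has moments of all orders and defines a Feller semigroup $(P_t)$ on $\C$. Let $M_T<\infty$ be the least constant with
\[
\E\sup_{t\le T}\|X^y_t-X^z_t\|\le M_T\|y-z\| .
\]
For $0<\alpha\le1$ let $\W_\alpha$ be the Kantorovich distance for the metric $\rho_\alpha(y,z)=1\wedge\|y-z\|^\alpha$. By Jensen's inequality,
\begin{equation}\label{trivial}
\W_\alpha\bigl(P_T(y,\cdot),P_T(z,\cdot)\bigr)\le M_T^\alpha\,\rho_\alpha(y,z).
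\end{equation}

We use two kinds of brackets. The first applies to arbitrary memory.
\smallskip

\emph{Vertical brackets.} For tame $U$ the derivative $DU(x)$ is a matrix valued measure on $[-r,0]$. Let $\partial U(x)$ be its atom at $0$ and put $[U,V]=\partial V\,U-\partial U\,V$, which is again tame. Let $\mathcal L$ be the smallest family that contains $V_1,\dots,V_m$ and is stable under $[V_i,\cdot\,]$ for $1\le i\le m$.
\smallskip

\emph{Lagged brackets.} Suppose that the equation has \emph{point delays}, that is,
\[
V_i(x)=v_i\bigl(x(-r_0),\dots,x(-r_k)\bigr),\qquad 0=r_0<r_1<\dots<r_k\le r .
\]
The delays need not be commensurate. Write $\partial_j$ for the derivative in the argument with index $j$, and let $\bar v_0=v_0-\frac12\sum_{i\ge1}\partial_0v_i\,v_i$. Let $\Gamma\subset\R$ be the additive group generated by the delays. On the space of families $u=(u_\tau)_{\tau\in\Gamma}$, $u_\tau\in\R^d$, where $u_\tau$ stands for $X(t+\tau)$, define vector fields $A_0$ and $A_{i,\tau}$, $1\le i\le m$, $\tau\in\Gamma$, by
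\begin{align*}
(A_0)_\sigma(u)&=\bar v_0(u_{\sigma-r_0},\dots,u_{\sigma-r_k}),\\
(A_{i,\tau})_\sigma(u)&=\delta_{\sigma\tau}\,v_i(u_{\tau-r_0},\dots,u_{\tau-r_k}).
\end{align*}
A \emph{lagged bracket of depth} $|\tau|+(n+4)r$ is a field obtained from some $A_{i,\tau}$ by applying $n\ge0$ operations $U\mapsto[A,U]=DU\,A-DA\,U$, where each $A$ is $A_0$ or some $A_{j,\sigma}$. Only finitely many lags occur in such a field, as indices of variables or of non-zero components. Each operation extends their range by at most $r$ on either side, so their modulus is at most the depth minus $3r$. Let $E_0\cong\R^d$ be the space of families that vanish at all lags other than $0$.

\begin{defi}
A time $t\in\,]r,T-r[$ is a \emph{H\"ormander time} of a path $\omega\in C([0,T],\R^d)$ if one of the following holds.
\begin{itemize}
\item[(H1)] The vectors $U(\omega_t)$, $U\in\mathcal L$, span $\R^d$.
\item[(H2)] The equation has point delays, and there are finitely many lagged brackets of depth less than $t\wedge(T-t)$ whose span contains $E_0$ at every $u$ near $(\omega(t+\tau))_\tau$. Nearness refers to the finitely many variables of these brackets.
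\end{itemize}
The path is \emph{good} if its H\"ormander times contain a closed interval of length $r$. We put
\[
q_T(x)=\P\bigl(X^x|_{[0,T]}\text{ is not good}\bigr)
\]
and call $x$ \emph{regular} if $q_T(x)<1$ for some $T$.
\end{defi}

For $k=0$ the spanning condition in (H2) is the classical parabolic H\"ormander condition. Good paths form an open set, and a path is good as soon as one of its pieces is. Hence $q_T(x)$ is upper semicontinuous in $x$ and non-increasing in $T$, and the regular segments form an open set.

The following smoothing estimate takes the place of the Harnack inequality.

\begin{theorem}\label{smooth}
For all $T>r$, $0<\alpha<1$ and $x\in\C$,
\begin{equation}\label{main}
\limsup_{y,z\to x,\ y\ne z}\frac{\W_\alpha\bigl(P_T(y,\cdot),P_T(z,\cdot)\bigr)}{\|y-z\|^\alpha}\le M_T^\alpha\,q_T(x)^{1-\alpha}.
\end{equation}
\end{theorem}

Invariant measures are always probability measures. A \emph{Lyapunov function} is a continuous $\Phi:\C\to[1,\infty[$ with bounded sublevel sets such that, for some $C_0,c>0$,
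\begin{equation}\label{lyap}
P_t\Phi\le C_0(e^{-ct}\Phi+1),\qquad t\ge0 .
\end{equation}
By It\^o's formula, $\Phi(x)=1+\|x\|^2$ is one if $V_1,\dots,V_m$ are bounded and
\begin{equation}\label{dissip}
\langle V_0(x),x(0)\rangle\le C-c|x(0)|^2 .
\end{equation}
A segment is \emph{accessible} if for each of its neighbourhoods $O$ and each $x\in\C$ there is $t$ with $P_t(x,O)>0$. Our main result is the following.

\begin{theorem}\label{erg}
{\rm(a)} Let $\mu$ be an ergodic invariant measure whose support contains a regular segment. Then $\mu(\supp\nu)=0$ for every other ergodic invariant measure $\nu$.

{\rm(b)} Suppose that there is a Lyapunov function and that every segment is regular. Then there are only finitely many ergodic invariant measures $\mu_1,\dots,\mu_n$, $n\ge1$, and their supports are disjoint. There are continuous $h_j\ge0$ with $\sum_jh_j=1$ and constants $C,\gamma>0$ such that
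\begin{equation}\label{mix}
\W_1\Bigl(P_t(x,\cdot),\sum_{j=1}^nh_j(x)\mu_j\Bigr)\le C\,\Phi(x)\,e^{-\gamma t}\qquad\forall\,x\in\C,\ t\ge0 .
\end{equation}
Moreover, $n=1$ if and only if there is an accessible segment.

{\rm(c)} If there is a Lyapunov function and one segment is both accessible and regular, then the invariant measure is unique and \eqref{mix} holds with $n=1$.
\end{theorem}

If the noise fields alone generate all directions, accessibility is automatic. For tame coefficients this extends the uniqueness and mixing theorems of \cite{HMS} from elliptic to hypoelliptic noise. No uniformity of the spanning condition is needed, and the memory in the drift may act in every direction with arbitrary strength.

\begin{cor}\label{strong}
Assume that $\{U(x):U\in\mathcal L\}$ spans $\R^d$ for every $x\in\C$. Then $P_t(x,\cdot)$ has full support for $t>r$, and there is at most one invariant measure. If there is a Lyapunov function, then \eqref{mix} holds with $n=1$.
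\end{cor}

At the other extreme, let $m=1$, $v_1\equiv e\in\R^d$ and $k\ge1$. The components of $[A_0,A_{1,-r_k}]$ sit at the lags $r_j-r_k\le0$, and only the one at lag $0$ depends on $u_0$. Bracketing $n\ge1$ more times with $A_{1,0}$ therefore gives the $E_0$-valued field
\begin{equation}\label{mixed}
-\partial_{0,e}^{\,n}\,\partial_{k,e}\,v_0(u_{-r_0},\dots,u_{-r_k}),
\end{equation}
where $\partial_{j,e}$ is the derivative $\partial_j$ in direction $e$. This leads to a genericity result.

\begin{cor}\label{generic}
Let $V_0$ have point delays with $k\ge1$ and satisfy \eqref{dissip}. Let $|e|=1$, let $W$ be a scalar Brownian motion, and let $2N\ge(k+2)d$. Then for Lebesgue almost every
\[
p(s)=\sum_{n=1}^N(a_n\cos ns+b_n\sin ns),\qquad a_n,b_n\in\R^d,
\]
the conclusions of Theorem \ref{erg}{\rm(b)} hold for
\[
\dd X(t)=\bigl[V_0(X_t)+p\bigl(\langle e,X(t)+X(t-r_k)\rangle\bigr)\bigr]\dd t+e\dd W(t).
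\]
\end{cor}

\begin{rem}
One cannot replace $\W_1$ by total variation, even for additive noise. Take $d=2$, $r=1$, $\kappa\ne0$ and
\begin{align*}
\dd X^1(t)&=-X^1(t)\dd t+\dd W(t),\\
\dot X^2(t)&=-X^2(t)+\kappa\bigl(a(t)\cos X^1(t)+b(t)\sin X^1(t)\bigr),
\end{align*}
where $a(t)=\arctan X^1(t-1)$ and $b(t)=\arctan X^2(t-1)$. The field $A_{1,0}$ and the fields \eqref{mixed} with $n=1,2$ span $E_0$ everywhere, and \eqref{dissip} holds. The zero segment is accessible, since $X^1$ can stay near $0$ for any length of time. So \eqref{mix} holds with $n=1$.

On the other hand, a piece of the path at positive times determines $a\cos X^1+b\sin X^1$ on the same interval. The quadratic covariation of this process with $X^1$ has density $-a\sin X^1+b\cos X^1$; the increments of $a$ and $b$ are small and known in advance, so they do not contribute. Thus $a$ and $b$ are determined, and by iteration the initial segment can be recovered from $X_t$. Hence $P_t(x,\cdot)\perp P_t(y,\cdot)$ for all $t$ and all $x\ne y$. In particular neither the Harnack inequality nor the strong Feller property of \cite{ERS} holds.
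\end{rem}

\begin{rem}
Brackets with the drift may not be computed with a frozen past. The system
\[
\dd X^1(t)=-X^1(t)\dd t+\dd W(t),\qquad \dot X^2(t)=X^1(t)-X^1(t-1)
\]
satisfies the parabolic H\"ormander condition in the present variable. But $x^2(0)-\int_{-1}^0x^1(s)\dd s$ is conserved. Each of its level sets carries an invariant measure, and the left side of \eqref{main} is at least $2^{-\alpha}$. Condition (H2) detects this, because $[A_0,A_{1,0}]$ has a component at lag $1$.
\end{rem}

\begin{rem}
The use of approximate controllability of the linearisation to prove mixing goes back to Hairer and Mattingly \cite{HM}; a qualitative version is due to Kuksin, Nersesyan and Shirikyan \cite{KNS}. Criteria which combine compactness, a dense Malliavin range and finitely many Cameron--Martin shifts, in the spirit of our proof of Theorem \ref{smooth}, appear in \cite{LLS} and the work discussed there. Vertical brackets are used in \cite{CE,ORS}. Lagged brackets are relatives of the semi-brackets of \cite{CE} and of the extended Lie brackets of control theory \cite{CMM}. The main new steps here are Lemmas \ref{vert}--\ref{null}, which pass from brackets to the whole segment. Our condition is sufficient but not necessary, and the rate $\gamma$ is not explicit.
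\end{rem}

\section{Proofs}

We work on Wiener space with its augmented filtration $(\F_t)$ and put $W^0(t)=t$. Until the end of the proof of Theorem \ref{smooth}, $x$ and $T>r$ are fixed and $X=X^x$. For random quantities, $O(\cdot)$ and $o(\cdot)$ refer to every $L^p$-norm, $p<\infty$, uniformly in the time parameters.
\smallskip

\textit{The linearised equation.} Let $Q$ be an adapted c\`adl\`ag process which vanishes on $[-r,0[$ and has $|Q|_p:=(\E\sup_{t\le T}|Q(t)|^p)^{1/p}<\infty$ for all $p$. Let $Y=\Sol Q$ be the solution, vanishing on $[-r,0[$, of
\begin{equation}\label{lin}
Y(t)=Q(t)+\sum_{i=0}^m\int_0^tDV_i(X_s)Y_s\dd W^i(s).
\end{equation}
The measures $DV_i(X_s)$ act on discontinuous segments by integration. By \eqref{mono}, $\langle DV_0(y)\xi,\xi(0)\rangle\le L\|\xi\|^2$ for $\xi\in\C$, and $DV_1,\dots,DV_m$ are bounded. It\^o's formula for the continuous process $Y-Q$ and the inequalities of Burkholder and Gronwall give
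\begin{equation}\label{est}
|\Sol Q|_p\le C_p|Q|_{2p},\qquad p\ge2 .
\end{equation}
If $Q$ vanishes before time $s$ and $\eta$ is an $\F_s$-measurable scalar, then $\Sol(\eta Q)=\eta\,\Sol Q$ by uniqueness. For $0\le s<T-r$ define the response to a kick, a random linear map $K(s):\R^d\to\C$, by
\[
K(s)e=\bigl(\Sol(e\one_{[s,T]})\bigr)_T .
\]
Thus an adapted step process $Q=\sum_n\eta_n\one_{[t_n,T]}$ with $t_n<T-r$ has $(\Sol Q)_T=\sum_nK(t_n)\eta_n$.

If $Y$ satisfies $\dd Y=\sum_iDV_i(X_t)Y_t\dd W^i$ on $[a,T]$, whatever its past, then
\begin{equation}\label{restart}
\begin{gathered}
Y\one_{[a,T]}=\Sol Q,\qquad\text{where}\\
Q(t)=\one_{t\ge a}\Bigl(Y(a)+\sum_{i=0}^m\int_a^tDV_i(X_s)(Y\one_{[-r,a[})_s\dd W^i(s)\Bigr).
\end{gathered}
\end{equation}

The map $s\mapsto K(s)$ is continuous in every $L^p$. Indeed, for $I=e\one_{[s,s'[}$ we have $\Sol I=I+\Sol Q$ with $Q=\sum_i\int_0^\cdot DV_i(X_t)I_t\dd W^i$. The measures $DV_i(X_t)$ depend continuously on $t$ in variation norm, so along each path all their atoms lie in one countable set. As $s,s'\to s_0$, the integrands therefore tend to $0$ for almost all $t$, and $|Q|_p\to0$ by dominated convergence. Using Riemann sums and \eqref{est} we obtain, for continuous adapted $f$ with all $|f|_p$ finite,
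\begin{equation}\label{aver}
\frac1h\Bigl(\Sol\int_0^\cdot\one_{[s,s+h]}f\dd t\Bigr)_T=\frac1h\int_s^{s+h}K(t)f(t)\dd t\longrightarrow K(s)f(s)
\end{equation}
in $L^2$ as $h\downarrow0$.

We also need an expansion of tame functionals $U$. By Dini's theorem, $|DU(y)|([-h,0[)\to0$ uniformly for $y$ in compact sets. Let $\bar X$ be the path $X$ stopped at time $s$, and let $s\le t\le s+h$. Then $X_t-\bar X_t$ is $O(\sqrt h)$ and is supported in $[-h,0]$. Hence Taylor's formula gives
\begin{equation}\label{taylor}
U(X_t)=U(\bar X_t)+\partial U(X_s)\bigl(X(t)-X(s)\bigr)+o(\sqrt h).
\end{equation}

For $\xi\in\C$ let $J^\xi$ solve the homogeneous linearised equation with initial segment $\xi$. For deterministic $g\in L^2([0,T],\R^m)$ put
\[
D^g=\Sol\int_0^\cdot\sum_{i=1}^mV_i(X_t)g^i(t)\dd t .
\]
Let $g_0=0,g_1,g_2,\dots$ enumerate a dense $\mathbb Q$-linear subspace of $L^2$ consisting of step functions, and let
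\[
R=\overline{\{D_T^{g_l}:l\ge0\}}\subset\C .
\]
Almost surely $R$ is a closed linear subspace. The property ``$Z\in R$ a.s.'' is preserved by limits in probability and by linear combinations with \emph{arbitrary} random coefficients. By \eqref{est}, every $D_T^g$ has this property.

\begin{lemma}\label{vert}
For $U\in\mathcal L$ and $0<s<T-r$ we have $K(s)U(X_s)\in R$ a.s.
\end{lemma}

\textit{Proof.} For $U=V_i$ this follows from \eqref{aver}. Assume it for $U$ and fix $1\le i\le m$. Divide an interval $[a,b]\subset\,]0,T-r[$ into cells $[t_n,t_{n+1}]$ of length $h$. Put
\[
U_n=U(X_{t_n}),\qquad\Delta_n^j=W^j(t_{n+1})-W^j(t_n),\qquad Y^n=\Sol(U_n\one_{[t_n,T]}).
\]
By assumption,
\[
Z_h=\sum_n\Delta^i_n\bigl(K(t_n)U_n-K(t_{n+1})U_{n+1}\bigr)\in R\quad\text{a.s.}
\]
Apply \eqref{restart} to $Y^n$ at time $t_{n+1}$, when $\Delta_n^i$ is known. This gives $Z_h=(\Sol Q_h)_T$ with the adapted process
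\begin{align*}
Q_h(t)={}&\sum_{t_{n+1}\le t}\Delta_n^i\bigl(Y^n(t_{n+1})-U_{n+1}\bigr)\\
&+\sum_{j=0}^m\int_0^tDV_j(X_s)\Bigl(\sum_{t_{n+1}\le s}\Delta_n^iY^n\one_{[t_n,t_{n+1}[}\Bigr)_s\dd W^j(s).
\end{align*}
The $O(1/h)$ summands inside the integral have disjoint supports and are $O(\sqrt h)$. So their sum tends to zero in every $|\cdot|_p$, and so does the second line.

For $s\in[t_n,t_{n+1}]$ the segment $Y^n_s$ is supported in $[-h,0]$. Hence $DV_j(X_s)Y^n_s=(\partial V_j\,U)(X_{t_n})+o(1)$. Together with \eqref{taylor} this yields
\begin{align*}
Y^n(t_{n+1})&=U_n+\sum_{j\ge1}(\partial V_j\,U)(X_{t_n})\Delta_n^j+o(\sqrt h),\\
U_{n+1}&=\bar U_n+\sum_{j\ge1}(\partial U\,V_j)(X_{t_n})\Delta_n^j+o(\sqrt h),
\end{align*}
where $\bar U_n$ is $\F_{t_n}$-measurable and $\bar U_n-U_n=o(1)$. The terms $\Delta_n^i(U_n-\bar U_n)$ and $[V_j,U](X_{t_n})(\Delta^i_n\Delta^j_n-\delta_{ij}h)$ are martingale differences of size $o(\sqrt h)$, so their partial sums tend to zero uniformly. Therefore
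\[
Q_h\to-\int_0^\cdot\one_{[a,b]}(t)\,[V_i,U](X_t)\dd t
\]
in every $|\cdot|_p$. By \eqref{est} the response to this limit lies in $R$. Now \eqref{aver} gives the claim for $[V_i,U]$. \hfill$\Box$
\smallskip

For point delays write $\bX(t)=(X(t+\tau))_\tau$, and for a lagged bracket $U$ put
\[
F_U(t)=\sum_\tau K(t+\tau)\,U_\tau(\bX(t)).
\]

\begin{lemma}\label{lag}
If $U$ has depth $\ell$ and $\ell<t<T-\ell$, then $F_U(t)\in R$ a.s.
\end{lemma}

\textit{Proof.} For $U=A_{i,\tau}$ this is part of Lemma \ref{vert}. Assume it for $U$ and fix $t\in\,]\ell+r,T-\ell-r[$. Every lag $\sigma$ occurring in $U$ then has $4r<t+\sigma<T-4r$. We expand $F_U(t)-F_U(t-h)$ using the windows $I_\tau=[t+\tau-h,t+\tau[$. Only finitely many lags $\tau$, independent of $h$, will be involved. We take $h$ so small that their windows have disjoint closures.

\emph{Step 1: moving the kicks.} Fix $\sigma$ with $U_\sigma\not\equiv0$. Let $\gamma$ range over the finite sums of the positive delays, and let $n(\gamma)$ be the least possible number of summands, with $n(0)=0$. Define a matrix valued process $\Pi^\sigma$ on $[-r,T]$ as follows. It vanishes outside the windows $I_{\sigma+\gamma}$. On these windows, taken in increasing order, it solves the homogeneous linearised equation, starting from the identity on $I_\sigma$ and from $0$ on the others.

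If $s$ lies in none of these windows, then neither does any $s-r_j$. So the equation holds between the windows too, and
\[
\Pi^\sigma=\Sol\Bigl(\mathrm{Id}\,\one_{[t+\sigma-h,T]}-\sum_\gamma\Pi^\sigma\bigl((t+\sigma+\gamma)-\bigr)\one_{[t+\sigma+\gamma,T]}\Bigr).
\]
The window with index $\gamma$ is forced only by those with index $\gamma-r_j$, and $n(\gamma-r_j)\ge n(\gamma)-1$. By induction, $\Pi^\sigma=O(h^{n(\gamma)/2})$ uniformly on $I_{\sigma+\gamma}$. Windows that meet $[T-r,T]$ have $n(\gamma)\ge3$. Taking the segment at time $T$ and using \eqref{est}, we get
\begin{equation}\label{move}
K(t+\sigma-h)=\sum_{n(\gamma)\le2}K(t+\sigma+\gamma)\,\Pi^\sigma\bigl((t+\sigma+\gamma)-\bigr)+O(h^{3/2}).
\end{equation}

\emph{Step 2: expansion.} All increments used from now on belong to windows whose lags lie within $2r$ of a lag of $U$, hence to positive times. For $a=(i,\tau)$ and $0\le s\le h$ let
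\[
B^a(s)=W^i(t+\tau-h+s)-W^i(t+\tau-h).
\]
These are finitely many independent Brownian motions. Put $B^a=B^a(h)$ and $\BB^{ab}=\int_0^hB^a(s)\circ\mathrm dB^b(s)$. Write $\approx$ for equality up to $O(h^{3/2})$ and a sum $\sum_{a,b}c_{ab}(h)\BB^{ab}$, where the coefficients are bounded, uniformly in $h$, by a random variable with all moments. Note that $B^aB^b=\BB^{ab}+\BB^{ba}\approx0$.

Insert the first order expansions of the integrands into the equations for $X$ and $\Pi^\sigma$ on $I_\tau$. This is ordinary It\^o calculus, because the integrands involve only $I_\tau$ and earlier windows. With all fields evaluated at $\bX(t-h)$, we obtain
\begin{align}
X(t+\tau)-X(t+\tau-h)&\approx\sum_a(A_a)_\tau B^a+h\,(A_0)_\tau,\label{expX}\\
\Pi^\sigma\bigl((t+\tau)-\bigr)&\approx\delta_{\sigma\tau}\mathrm{Id}+\sum_a\frac{\partial(A_a)_\tau}{\partial u_\sigma}B^a+h\,\frac{\partial(A_0)_\tau}{\partial u_\sigma}.\label{expP}
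\end{align}
To check the terms of order $h$, note that the iterated It\^o integrals equal $\BB^{ab}-\frac h2\delta_{ab}$. For $a=b=(i,\tau)$ their coefficient is $\partial_0v_i\,v_i$ in \eqref{expX}. In \eqref{expP} it is
\[
\partial_0v_i\,\partial_jv_i+(\partial_0\partial_jv_i)v_i=\partial_j(\partial_0v_i\,v_i)
\]
if $\tau=\sigma+r_j$, and zero if $\tau-\sigma$ is not a delay. In both formulas this replaces $v_0$ by $\bar v_0$.

By \eqref{expX} and Taylor's formula,
\[
U(\bX(t))\approx U+\sum_aB^a\,DU\,A_a+h\,DU\,A_0 .
\]
By \eqref{move} and \eqref{expP},
\[
F_U(t-h)\approx\sum_\tau K(t+\tau)\Bigl(U+\sum_aB^a\,DA_a\,U+h\,DA_0\,U\Bigr)_\tau .
\]
In the difference $F_U(t)-F_U(t-h)$ the terms of order zero cancel. In the remaining terms the argument $\bX(t-h)$ may be replaced by $\bX(t)$. Hence
\begin{equation}\label{key}
F_U(t)-F_U(t-h)\approx\sum_aB^a\,F_{[A_a,U]}(t)+h\,F_{[A_0,U]}(t).
\end{equation}
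The sum includes every $a$ with $[A_a,U]\not\equiv0$, and the left side lies in $R$ a.s.

\emph{Step 3: separating the terms.} We use an argument akin to the true roughness of Brownian motion \cite{FS}. Take $h=h_n=2^{-n}$. By Borel--Cantelli, the remainder $O(h_n^{3/2})$ in \eqref{key}, divided by $h_n$, tends to zero a.s. The vectors
\[
\zeta_n=\bigl(h_n^{-1/2}B^a,\ h_n^{-1}\BB^{ab}\bigr)_{a,b}
\]
have a common law. If an open set $O$ meets its support, then the event $\{\zeta_n\in O\text{ infinitely often}\}$ has positive probability. It lies in the germ $\sigma$-field of the reversed Brownian motions $s\mapsto W(t+\tau-s)-W(t+\tau)$, so it has probability one by Blumenthal's law. Thus a.s.\ every point of the support is a limit point of $(\zeta_n)$.

By the Stroock--Varadhan support theorem, applied to straight lines, the support contains $(w,\frac12w\otimes w)$ for every vector $w$. Divide \eqref{key} by $\sqrt{h_n}$ and pass to a subsequence for which $w$ is the $a$-th unit vector. This gives $F_{[A_a,U]}(t)\in R$. Now move the sum over $a$ to the left side, which stays in $R$, divide by $h_n$, and take $w=0$. This gives $F_{[A_0,U]}(t)\in R$. \hfill$\Box$

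\begin{lemma}\label{null}
For each $\xi\in\C$, $J^\xi_T\in R$ a.s.\ on the event that $X|_{[0,T]}$ is good.
\end{lemma}

\textit{Proof.} There are countably many brackets. So for fixed $t$, Lemmas \ref{vert} and \ref{lag} show that $K(t)\R^d\subset R$ a.s.\ on the event that $t$ is a H\"ormander time. Since these times form an open set, it suffices to argue on the event that they contain $[a,a+r]$, for a fixed rational $a$.

Apply \eqref{restart} to $J^\xi$ at time $a$. The resulting $Q$ is continuous on $[a,T]$ and constant after $a+r$. It is therefore a limit, in every $|\cdot|_p$, of adapted step processes which jump only at deterministic times in $[a,a+r]$. On our event their responses lie in $R$. By \eqref{est} so does $J_T^\xi=(\Sol Q)_T$. \hfill$\Box$
\medskip

\textit{Proof of Theorem \ref{smooth}.} For $y\ne z$ near $x$ put $s=\|z-y\|$ and $\xi=(z-y)/s$. Let $\theta_g$ be the shift $W\mapsto W+\int_0^\cdot g\dd t$. For fixed step functions $g,g'$, condition \eqref{mono} gives $|X^z\circ\theta_{sg}-X^y|_p=O(s)$ and $|X^y-X|_p\to0$. As $y,z\to x$ we then have, uniformly in $\xi$,
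\begin{gather}
\E\bigl\|X_T^z\circ\theta_{sg}-X_T^y-s(J^\xi_T+D_T^g)\bigr\|=o(s),\label{diff}\\
\E\|J_T^\xi\circ\theta_{sg}-J_T^\xi\|+\E\|D_T^{g'}\circ\theta_{sg}-D_T^{g'}\|=O(s).\label{lip}
\end{gather}
Indeed, by Taylor's formula the processes inside the norms solve \eqref{lin} with a forcing of size $o(s)$, respectively $O(s)$, so \eqref{est} applies.

Fix $n$ and $\ve>0$. We select among the shifts $sg_0,\dots,sg_n$ by a partition of unity on Wiener space. For $\eta\in\C$ let $\delta_n(\eta)=\min_{l\le n}\|\eta+D_T^{g_l}\|$, and put
\[
w_l=\bigl(\delta_n(J_T^\xi)+\ve-\|J^\xi_T+D_T^{g_l}\|\bigr)_+,\qquad\chi_l=\frac{w_l}{w_0+\dots+w_n}.
\]
The denominator is at least $\ve$. So $\chi_l$ is a Lipschitz function of $J_T^\xi,D_T^{g_0},\dots,D_T^{g_n}$, and \eqref{lip} gives $\E|\chi_l\circ\theta_{sg_l}-\chi_l|=O(s)$. The density
\[
Z_l=\exp\Bigl(-s\int_0^T\langle g_l,\mathrm dW\rangle-\frac{s^2}2\int_0^T|g_l|^2\dd t\Bigr)
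\]
satisfies $\E|Z_l-1|=O(s)$. Let $f$ be $1$-Lipschitz for $\rho_\alpha$; we may assume $|f|\le1$. By the Cameron--Martin formula,
\begin{align*}
P_Tf(z)&=\sum_l\E\bigl[\chi_lf(X_T^z)\bigr]=\sum_l\E\bigl[Z_l\,(\chi_l\circ\theta_{sg_l})\,f(X_T^z\circ\theta_{sg_l})\bigr]\\
&=\sum_l\E\bigl[\chi_l\,f(X_T^z\circ\theta_{sg_l})\bigr]+O(s).
\end{align*}
Subtract $P_Tf(y)=\sum_l\E[\chi_lf(X_T^y)]$. On $\{\chi_l>0\}$ we have $\|J_T^\xi+D_T^{g_l}\|\le\delta_n(J_T^\xi)+\ve$. Using \eqref{diff} and $\alpha<1$, we get
\[
|P_Tf(z)-P_Tf(y)|\le s^\alpha\,\E\bigl(\delta_n(J_T^\xi)+\ve\bigr)^\alpha+o(s^\alpha),
\]
uniformly in $f$. By Kantorovich duality, and since $\ve$ is arbitrary, the left side of \eqref{main} is at most $\sup_{\|\xi\|=1}\E\,\delta_n(J_T^\xi)^\alpha$, for every $n$.

Almost surely $\delta_n\downarrow\dist(\cdot,R)$, uniformly on compact subsets of $\C$. Since $T>r$, Kolmogorov's criterion shows that $\{J_T^\xi:\|\xi\|=1\}$ is tight. Also $\delta_n(J_T^\xi)\le\|J_T^\xi\|$, which is bounded in $L^2$. So we may let $n\to\infty$ uniformly in $\xi$, and the left side of \eqref{main} is at most
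\[
\sup_{\|\xi\|=1}\E\,\dist(J_T^\xi,R)^\alpha .
\]
By Lemma \ref{null} the distance vanishes outside an event of probability $q_T(x)$. It never exceeds $\|J_T^\xi\|$, and $\E\|J_T^\xi\|\le M_T$ by \eqref{diff}. H\"older's inequality gives \eqref{main}. \hfill$\Box$
\medskip

\textit{Proof of Theorem \ref{erg}(a).} The set $\supp\nu$ is closed and invariant, so its $\mu$-measure is $0$ or $1$. Suppose that it is $1$.

The regular set has positive $\mu$-measure. By ergodicity the stationary path a.s.\ has a good piece, so $q_T\to0$ $\mu$-a.e. Choose $T>r$ and a compact set $\K$ with $\mu(\K)>\frac12$ and $q_T\le2^{-8}$ on $\K$. Then choose $\alpha\le\frac12$ with $M_T^\alpha\le2$. Let $\lambda=\frac14$ on $\K$ and $\lambda=2$ elsewhere. By \eqref{main}, compactness and \eqref{trivial}, there is $\delta>0$ such that
\begin{equation}\label{step}
\W_\alpha\bigl(P_T(y,\cdot),P_T(z,\cdot)\bigr)\le\lambda(y)\rho_\alpha(y,z)\qquad\text{if }\rho_\alpha(y,z)\le\delta .
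\end{equation}
Put $\pi_n=\prod_{l<n}\lambda(X_{lT})$. Since $\mu(\log\lambda)<0$, Birkhoff's theorem shows that $\pi_n\to0$ with positive probability under the stationary law.

Take a bounded Lipschitz $f$ with $\mu(f)\ne\nu(f)$. The function $\bar f=\frac1T\int_0^TP_tf\dd t$ is bounded and Lipschitz, and the variables $\bar f(X_{lT})-\frac1T\int_{lT}^{(l+1)T}f(X_t)\dd t$ are bounded martingale differences. Hence $\frac1n\sum_{l<n}\bar f(X_{lT})\to\mu(f)$ a.s.\ for $\mu$-a.e.\ initial segment, and likewise for $\nu$. Call such segments typical. There are a $\mu$-typical $x\in\supp\nu$ and $A<\infty$ such that, starting from $x$, the event $G=\{\pi_n\to0,\ \sup_n\pi_n\le A\}$ has probability $p>0$. Choose a $\nu$-typical $y$ with $\rho_\alpha(x,y)<p\delta/A$.

Run a Markov chain $(X_{nT},Y_{nT})$ from $(x,y)$ whose steps are $\W_\alpha$-optimal couplings; these can be chosen measurably \cite[Corollary 5.22]{Vi}. By \eqref{step}, the sequence $\rho_\alpha(X_{nT},Y_{nT})/\pi_n$, stopped when its numerator first exceeds $\delta$, is a non-negative supermartingale. It exceeds $\delta/A$ with probability less than $p$. So with positive probability $G$ occurs and the supermartingale stays at most $\delta/A$. On this event it is never stopped, and $\|X_{nT}-Y_{nT}\|\to0$. This gives $\mu(f)=\nu(f)$, a contradiction. \hfill$\Box$
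\medskip

\textit{Proof of Theorem \ref{erg}(b) and (c).} For fixed $t\ge r$ the measures $P_t(x,\cdot)$, with $x$ in a bounded set, are tight by Kolmogorov's criterion. Together with \eqref{lyap} this shows that $\{P_t(x,\cdot):t\ge r\}$ is tight for each $x$.

\emph{Step 1: $q_T\to0$ uniformly on compact sets.} The limit $q=\lim_Tq_T$ is upper semicontinuous and less than $1$, so $\sup_\K q<1$ for compact $\K$. Let $N$ be the event that $X^x$ has no good piece. Then $\P(N\,|\,\F_n)\le q(X_n^x)$. By L\'evy's zero-one law, $q(X_n^x)\to1$ a.s.\ on $N$. Hence $\P(N)\le\liminf_nP_n(x,\K^c)$ for every compact $\K$, and $q(x)=\P(N)=0$. Dini's theorem gives the uniformity.

\emph{Step 2: a Doeblin--Fortet inequality.} With $\alpha$ to be chosen, we use a weighted distance as in \cite{HMS}:
\[
\tilde\rho(x,y)=\bigl(\rho_\alpha(x,y)\Psi\bigr)^{1/2},\qquad\Psi=\Phi(x)+\Phi(y).
\]
Let $[f]=\sup_{x\ne y}|f(x)-f(y)|/\tilde\rho(x,y)$ and $|f|_\Phi=\sup|f|/\Phi$. Let $\mathcal B$ be the Banach space of complex functions with finite norm $[f]+|f|_\Phi$. By the Cauchy--Schwarz inequality,
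\begin{equation}\label{cs}
|P_tf(x)-P_tf(y)|^2\le[f]^2\;\W_\alpha\bigl(P_t(x,\cdot),P_t(y,\cdot)\bigr)\,C_0(e^{-ct}\Psi+2).
\end{equation}
In particular $P_t$ is bounded on $\mathcal B$, locally uniformly in $t$.

Let $\mathcal D=\{\Phi\le32C_0\}$ and fix $\eta\in\,]0,\frac12]$ with $24C_0\sqrt\eta\le\frac14$. Choose a compact $\K$ with $P_r(x,\K)\ge1-\eta$ on $\mathcal D$. Next choose $T>r$ with $q_T\le\eta$ on $\K$ and $C_0e^{-cT}\le\frac1{16}$. Put $t_0=T+r$, and finally choose $\alpha\le\frac12$ with $M_{t_0}^\alpha\le2$. By \eqref{main} and compactness there is $\delta\in\,]0,1[$ such that
\[
\W_\alpha\bigl(P_T(y,\cdot),P_T(z,\cdot)\bigr)\le3\sqrt\eta\,\|y-z\|^\alpha\qquad\text{if }y\in\K,\ \|y-z\|\le\delta .
\]
We distinguish three cases.

If $\Psi\ge32C_0$, then $C_0(e^{-ct_0}\Psi+2)\le\Psi/8$. By \eqref{trivial}, the right side of \eqref{cs} at $t=t_0$ is at most $\frac14[f]^2\tilde\rho(x,y)^2$.

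If $x,y\in\mathcal D$ and $\|x-y\|\le\eta\delta/M_r$, the event $G=\{X_r^x\notin\K\text{ or }\|X_r^x-X_r^y\|>\delta\}$ has probability at most $2\eta$. Therefore
\begin{align*}
\W_\alpha\bigl(P_{t_0}(x,\cdot),P_{t_0}(y,\cdot)\bigr)&\le\E\bigl[(3\sqrt\eta+2\cdot\one_G)\|X_r^x-X_r^y\|^\alpha\bigr]\\
&\le12\sqrt\eta\,\|x-y\|^\alpha .
\end{align*}
Since $C_0(e^{-ct_0}\Psi+2)\le2C_0\Psi$, we get the same bound as in the first case.

For all other pairs, $x,y\in\mathcal D$ and $\tilde\rho(x,y)$ is bounded below, so that $|P_{t_0}f(x)-P_{t_0}f(y)|\le C|f|_\Phi\,\tilde\rho(x,y)$.

Thus $[P_{t_0}f]\le\frac12[f]+C|f|_\Phi$. As $|P_tf|_\Phi\le2C_0|f|_\Phi$ for all $t$, iteration gives
\begin{equation}\label{DF}
[P_{nt_0}f]\le2^{-n}[f]+C|f|_\Phi,\qquad n\ge1 .
\end{equation}

\emph{Step 3: the spectrum.} We use Hennion's theorem \cite{He}. Suppose that a bounded operator $P$ maps the unit ball to a set which is totally bounded in a weaker norm $|\cdot|$, and that $\|P^nf\|\le\vartheta^n\|f\|+C|f|$ for all $n$. Then its essential spectral radius is at most $\vartheta$.

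Functions in the unit ball of $\mathcal B$ satisfy $|f|\le C\Phi^{1/2}$, so $|P_{t_0}f|/\Phi$ is uniformly small outside a large sublevel set of $\Phi$. On such a set the kernels $P_{t_0}(x,\cdot)$ are tight and $P_{t_0}\Phi$ is bounded. Up to a uniformly small error, $P_{t_0}f$ therefore depends there only on the restriction of $f$ to a compact set. By the Arzel\`a--Ascoli theorem, the image of the unit ball is totally bounded for $|\cdot|_\Phi$.

So $P_{t_0}$ is quasi-compact, and it is power bounded by \eqref{DF}. Hence $\mathcal B=\mathcal E\oplus\mathcal E'$, where $\mathcal E$ is finite dimensional and spanned by eigenfunctions with unimodular eigenvalues, and $P_{t_0}$ has spectral radius less than $1$ on $\mathcal E'$. Both spaces are invariant under every $P_t$, and $P_t$ decays exponentially on $\mathcal E'$. Since $t\mapsto P_tf(x)$ is continuous, $(P_t)$ is a continuous matrix semigroup on $\mathcal E$. So $\mathcal E$ is spanned by functions $f\ne0$ with $P_tf=e^{i\beta t}f$, $\beta\in\R$.

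We claim that $\beta=0$. Letting $t\to\infty$ in $|f|\le P_t|f|\le CP_t\Phi$ shows that $f$ is bounded. The Krylov--Bogoliubov construction, started at a point where $f\ne0$, gives an invariant $\mu$ with $\mu(|f|)>0$. For the stationary process, $\E|f(X_t)-e^{i\beta t}f(X_0)|^2=0$. By continuity,
\begin{equation}\label{rot}
f(X_t^y)=e^{i\beta t}f(y)\quad\text{a.s., for all }y\in\supp\mu .
\end{equation}
Let $\varphi:\mathbb C\to[0,1]$ be Lipschitz. Apply \eqref{DF} to $\varphi(e^{-i\beta nt_0}f)$, use \eqref{rot} and let $n\to\infty$. This gives
\[
|\varphi(f(y))-\varphi(f(z))|\le C\tilde\rho(y,z),\qquad y,z\in\supp\mu,
\]
with $C$ independent of $\varphi$. Hence $f$ is locally constant on $\supp\mu$. Take $y\in\supp\mu$ with $f(y)\ne0$. The process $X^y_t$ stays in $\supp\mu$ and tends to $y$ as $t\to0$, so \eqref{rot} forces $\beta=0$.

\emph{Step 4: conclusion.} We have shown that $\|P_t-P_\infty\|_{\mathcal B\to\mathcal B}\le Ce^{-\gamma t}$ for a projection $P_\infty$ of finite rank. The bounded Lipschitz functions embed continuously in $\mathcal B$. By tightness, $P_t(x,\cdot)$ thus converges to a probability measure $\mu_x$ at the rate stated in \eqref{mix}. It is invariant by the Feller property.

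Distinct ergodic measures are mutually singular, hence linearly independent as functionals on the bounded Lipschitz functions. They satisfy $\mu(f)=\mu(P_\infty f)$, so their number $n$ is at most the rank of $P_\infty$. The ergodic decomposition gives $\mu_x=\sum_jh_j(x)\mu_j$. Choose bounded Lipschitz $f_j$ with $\mu_i(f_j)=\delta_{ij}$. Then $h_j=P_\infty f_j$ is continuous and $\mu_j(h_j)=1$. Thus $h_j=1$ on $\supp\mu_j$, and the supports are disjoint.

An accessible segment lies in every non-empty closed invariant set, which forces $n=1$. Conversely, if $n=1$, every point of $\supp\mu_1$ is accessible by \eqref{mix}. This proves (b). In (c), the open set of regular segments is reached from every $x$ with positive probability. By the Markov property every $x$ is regular, and (b) applies. \hfill$\Box$
\medskip

\textit{Proof of Corollary \ref{strong}.} It suffices to prove the support statement. Then all invariant measures have full support, and since $q_T=0$ for $T>3r$, the other claims follow from Theorem \ref{erg}. We adapt the saturation argument of geometric control theory, with random signs to suppress resonances with the delays.

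Fix $x$, $T$ and a continuous path $\omega$ on $[-r,T]$ with $\omega_0=x$. We show that $\P(\sup|X^x-\omega|<\ve)>0$ for all small $\ve>0$. Let $\mathcal A$ be the class of smooth maps on $\C$ which are bounded together with each derivative. Replacing $V_i(y)$ by $V_i(\chi\circ y)$, where $\chi\in C_c^\infty(\R^d,\R^d)$ is the identity on a large ball, we may assume that $V_i\in\mathcal A$. This changes neither the probability in question nor the brackets near $\{\omega_t:0\le t\le T\}$.

By a drift we mean a finite sum $b(t,y)=\sum_j\varphi_j(t)U_j(y)$ with step functions $\varphi_j$ and $U_j\in\mathcal A$. Let $\Sigma(b)\subset C([-r,T],\R^d)$ be the support of the solution of \eqref{sfde} with $V_0$ replaced by $b$. Call $U\in\mathcal A$ \emph{free} if $\Sigma(b+\varphi U)\subset\Sigma(b)$ for all drifts $b$ and step functions $\varphi$. The free fields form a vector space. By Girsanov's theorem it contains $fV_i$ for all $i\ge1$ and all scalar $f\in\mathcal A$.

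We claim that $[U,V]$ is free if $U$ and $V$ are. It suffices to consider $\varphi=\one_{[a,a']}$, because constants can be absorbed into $U$. Choose step functions $\varphi_1,\varphi_2$ on $[0,1]$ with integral zero, whose primitives $\psi_j(s)=\int_0^s\varphi_j$ satisfy $\int_0^1\varphi_2\psi_1=1$. Then
\begin{equation}\label{loop}
\int_0^1(\varphi_1\,\partial U+\varphi_2\,\partial V)(\psi_1U+\psi_2V)\dd s=[U,V].
\end{equation}
Divide $[a,a']$ into cells $[t_n,t_{n+1}]$ of length $h$, and let $\epsilon_n$ be independent symmetric signs, independent of $W$. On the $n$-th cell add to $b$ the drift
\[
h^{-1/2}\epsilon_n\bigl(\varphi_1(s)U+\varphi_2(s)V\bigr),\qquad s=(t-t_n)/h,
\]
and call the solution $Y=Y^h$. Conditioning on the signs shows that $Y\in\Sigma(b)$ a.s.

On a cell, $Y$ oscillates by $O(\sqrt h)$. With $\bar Y$ denoting $Y$ stopped at $t_n$, the integral of the added drift over the cell is $\epsilon_nm_n+\epsilon_nm_n'$, where
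\begin{align*}
m_n&=h^{-1/2}\int_{t_n}^{t_{n+1}}(\varphi_1U+\varphi_2V)(\bar Y_t)\dd t=O(\sqrt h),\\
m_n'&=h^{-1/2}\int_{t_n}^{t_{n+1}}\bigl((\varphi_1U+\varphi_2V)(Y_t)-(\varphi_1U+\varphi_2V)(\bar Y_t)\bigr)\dd t=O(h).
\end{align*}
The $\epsilon_nm_n$ are martingale differences. Hence $\E|Y(t)-Y(t')|^4\le C|t-t'|^2$ on $[0,T]$, uniformly in $h$, and the family $(Y^h)$ is tight. It follows that \eqref{taylor} holds for $Y^h$, and that $m_n=o(\sqrt h)$ because the $\varphi_j$ have integral zero. Moreover, on the $n$-th cell,
\begin{align*}
Y(t)-Y(t_n)={}&\epsilon_n\sqrt h\,\bigl(\psi_1(s)U+\psi_2(s)V\bigr)(Y_{t_n})\\
&+\sum_{i\ge1}V_i(Y_{t_n})\bigl(W^i(t)-W^i(t_n)\bigr)+o(\sqrt h).
\end{align*}
By \eqref{taylor} and \eqref{loop}, $\epsilon_nm_n'$ is the sum of $h[U,V](Y_{t_n})$, a martingale difference of size $O(h)$, and $o(h)$. So the integral of the added drift differs from $\int_0^\cdot\one_{[a,a']}[U,V](Y_t)\dd t$ by a process that tends to zero in $|\cdot|_2$. By Gronwall's lemma, $Y^h$ converges to the solution with drift $b+\one_{[a,a']}[U,V]$. Since $\Sigma(b)$ is closed, the claim follows.

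The identity $f[V_i,U]=[V_i,fU]-(\partial f\,V_i)U$ now shows by induction that $fU$ is free for all $U\in\mathcal L$ and scalar $f\in\mathcal A$. By compactness there are finitely many $U_j\in\mathcal L$ such that $G=\sum_jU_jU_j^*$ is uniformly positive on the $\ve$-neighbourhood of $\{\omega_t\}$, if $\ve$ is small. There every $Z\in\mathcal A$ equals $\sum_j\langle U_j,G^{-1}Z\rangle U_j$. After a smooth cut-off of the matrix inversion, this is a free field.

Finally, add to \eqref{sfde} the drift $-\lambda(X(t)-\omega^\lambda(t))$, where $\omega^\lambda$ is a step function within $1/\lambda$ of $\omega$. The $V_i$ are bounded, so variation of constants shows that the solution tends to $\omega$ uniformly in probability as $\lambda\to\infty$. Until the solution leaves the $\ve$-tube around $\omega$, the added drift agrees with a combination of free fields with step function coefficients. Hence the open tube meets $\Sigma(V_0)$. \hfill$\Box$
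\medskip

\textit{Proof of Corollary \ref{generic}.} The perturbed drift is tame and satisfies \eqref{mono} and \eqref{dissip} with new constants. For $u\in\R^{(k+1)d}$ put $s=\langle e,u_{-r_0}+u_{-r_k}\rangle$. Up to sign, the fields \eqref{mixed} of the perturbed equation with $1\le n\le2N$ are the columns
\[
\partial_{0,e}^{\,n}\partial_{k,e}v_0(u)+p^{(n+1)}(s)
\]
of a $d\times2N$ matrix $H(u,p)$. The function $p''$ determines $p$ and solves a fixed linear differential equation of order $2N$. So for each $u$ the map $p\mapsto H(u,p)$ is an affine bijection, whose inverse is smooth in $(u,H)$.

The matrices of rank less than $d$ form a finite union of manifolds of codimension at least $2N-d+1>(k+1)d$. The set of $p$ for which $H(u,p)$ has rank less than $d$ for some $u$ is thus a smooth image of finitely many manifolds of dimension less than $2Nd$. It is therefore a null set. For every other $p$, finitely many lagged brackets span $E_0$ everywhere. Then $q_T\equiv0$ for large $T$, and Theorem \ref{erg}(b) applies. \hfill$\Box$

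\end{document}
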